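\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\bis}{\operatorname{bis}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Coarse separation and splittings in non-amenable groups: an exponential gap}
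\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a finitely generated non-amenable group, all coarsely separating families grow at least at some fixed exponential rate, unless the group acts non-trivially on a real tree with amenable arc-stabilisers or surjects onto a virtual surface group with amenable kernel. The same alternative holds for the treewidth of balls. It follows that a CAT(0) group is coarsely separable by a family of subexponential growth, or merely by families of arbitrarily small exponential rate, exactly when it virtually splits over a virtually abelian subgroup. We also prove the conjecture of Bensaid, Genevois, and Tessera on graph products of nilpotent groups.
\end{abstract}

\tableofcontents

\section{Introduction}

A group that splits over a small subgroup can be cut along a small subspace, and the search for converse statements is one of the oldest themes of geometric group theory. Stallings' theorem \cite{Sta} settles the case of finite subspaces. Dunwoody and Swenson \cite{DS} obtained splittings from virtually polycyclic subgroups of codimension one. When the separating subspace is not assumed to be a subgroup, the classical results prescribe its shape: it is a quasi-line for Papasoglu \cite{Pap}, and a coarse Poincar\'e duality space for Margolis \cite{Mar}.

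Bensaid, Genevois, and Tessera \cite{BGT1} proposed to prescribe only its volume growth. They showed that separation by a family of subexponential growth detects the virtually cyclic splittings of hyperbolic groups, with the usual exception of virtual surface groups \cite{BGT2}, and the abelian splittings of right-angled Artin groups \cite{BGT3}. They conjectured an analogue for graph products of nilpotent groups, and asked what happens for cocompact special groups \cite{BGT3} and for arbitrary groups \cite[Question~1.6]{BGT2}.

Our main theorem requires nothing from the group but non-amenability. It covers every subexponential growth function, and also all sufficiently small exponential rates. The definitions of coarse separation and of the growth $V_\cZ$ of a family $\cZ$ are recalled in \S\ref{sec:prelim}.

\begin{thm}\label{thm:Main}
Let $G$ be a finitely generated non-amenable group, endowed with a word metric. At least one of the following assertions holds:
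\begin{itemize}
\item[(i)] $G$ acts isometrically on a real tree, without global fixed point and with amenable arc-stabilisers;
\item[(ii)] $G$ has an amenable normal subgroup $N$ such that $G/N$ is virtually a closed surface group;
\item[(iii)] there exists $c>0$ such that every family $\cZ$ that coarsely separates $G$ satisfies $V_\cZ(r)\geq e^{cr}$ for all large $r$, and such that the ball of radius $r$ has treewidth at least $e^{cr}$ for all large $r$.
\end{itemize}
\end{thm}

The constant $c$ does not depend on $\cZ$. The assertion about treewidth shows that no infinite separating subspace is needed: a sequence of balls that can be cut efficiently already forces (i) or (ii). For comparison, bounded treewidth characterises virtually free groups \cite{KL}.

When amenable subgroups are well behaved, the alternative becomes an equivalence.

\begin{cor}\label{cor:FP}
Let $G$ be a finitely presented non-amenable group whose amenable subgroups are finitely generated and have subexponential growth in the metric of $G$. The following are equivalent:
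\begin{itemize}
\item[(a)] $G$ is coarsely separable by a family of subexponential growth;
\item[(b)] for every $\varepsilon>0$, $G$ is coarsely separable by a family of growth $O(e^{\varepsilon r})$;
\item[(c)] some finite-index subgroup of $G$ splits over an amenable subgroup.
\end{itemize}
The implication $(b)\Rightarrow(c)$ does not require the assumption on growth.
\end{cor}

This applies to hyperbolic groups, to groups hyperbolic relative to virtually nilpotent subgroups, and to CAT(0) groups, which include cocompact special groups. Our next corollary contains the conjecture from \cite{BGT3}, which concerns virtually nilpotent vertex-groups. For infinite cyclic vertex-groups, it gives a new proof of the main theorem of that article.

\begin{cor}\label{cor:GP}
Let $\Gamma$ be a finite non-empty graph and $\mathcal G$ a collection of infinite finitely generated groups of subexponential growth. Some family of subexponential growth coarsely separates the graph product $\Gamma\mathcal G$ exactly when $\Gamma$ is complete or has a separating (possibly empty) complete subgraph. In all the other cases, $\Gamma\mathcal G$ satisfies (iii).
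\end{cor}

\begin{cor}\label{cor:T}
Assertion (iii) holds for every infinite group with property (T), and for every finitely generated non-amenable group without non-abelian free subgroups.
\end{cor}

The proof of Theorem~\ref{thm:Main} has four ingredients.

{\bf Ingredient 1: Minimal cuts for a superharmonic weight.} The proofs of Stallings' theorem by Dunwoody \cite{Dun} and by Gromov and Kapovich \cite{Kap} select a cut of least size or least energy. We measure a cut by giving to an edge at $z$ the weight $\omega(z)^{1/k}$, where $\omega$ is a Green function and $k$ is large. This perimeter is almost $G$-invariant. The key observation is that its $k$th power is superharmonic, so a cut can be recentred at a negligible cost, however far it has to be moved. By building $\omega$ from all the convolution operators of norm less than one, we obtain in the limit a family of minimal cuts satisfying a spectral estimate (Theorem~\ref{thm:Cuts}).

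{\bf Ingredient 2: The structure of minimal cuts.} The minimal cuts of a finite graph are organised as a cactus \cite{DKL,CE}; see \cite{EP} for infinite graphs. Similarly, our cuts either provide a nested family or are the arcs of a circle. The spectral estimate forces the relevant stabilisers to be amenable (\S\ref{sec:structure}).

{\bf Ingredient 3: From nested families to real trees.} A nested family behaves like a foliation of codimension one. In the spirit of \cite{Pla,GLW,Lev}, we show that it has a transverse measure or contracting holonomy. Both cases lead to a tree (Theorem~\ref{thm:Tree}).

{\bf Ingredient 4: An invariant current.} In the circular case, the term of order $1/k$ in the perimeter defines a cross-ratio, hence a geodesic current, much as lengths of geodesics do in \cite{Ota}. If no lamination is preserved, this current makes $G$ a convergence group (Theorem~\ref{thm:Circle}).

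{\bf Recipe.} If (iii) fails, Ingredient~1 produces minimal cuts. If they provide a nested family, or a circle with an invariant lamination, Ingredient~3 gives (i). Otherwise, Ingredient~4 gives a virtually Fuchsian quotient with amenable kernel, hence (i) or (ii).

\paragraph{Discussion.} Assertion (iii) implies that the separation profile of $G$, in the sense of \cite{BST}, is bounded below by a positive power of $n$. It also gives a positive lower bound on the growth rates of the codimension-one subgroups of $G$.

Theorem~\ref{thm:Main} says nothing about amenable groups, and the constant $c$ is not effective. Nor does it fully answer \cite[Question~1.6]{BGT2}: a finiteness assumption is needed to turn the real tree into a splitting, and we do not control the growth of arc-stabilisers.

\begin{question}
If (ii) and (iii) fail, can the tree in (i) be chosen so that its arc-stabilisers have subexponential growth in $G$?
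\end{question}

\section{Preliminaries}\label{sec:prelim}

Until the end of \S\ref{sec:circle}, $G$ is a non-amenable group with a finite symmetric generating set $S\ni 1$. We write $|g|$ for the word length and $B(r)$ for the ball of radius $r$ centred at $1$. An \emph{edge} is a pair $(z,zs)$ with $z\in G$ and $s\in S$. Given $A\subset G$, we denote by $\partial A$ the set of edges with exactly one endpoint in $A$, and by $\partial_rA$ the set of those with $|z|\leq r$.

\begin{definition}[\cite{BGT1}]
A family $\cZ$ of subsets \emph{coarsely separates} $G$ if there exists $L\geq0$ with the following property. For every $D$, there is $Z\in\cZ$ such that the complement of the $L$-neighbourhood $Z^{+L}$ has two components containing points at distance $\geq D$ from $Z$. The \emph{growth} of $\cZ$ is $V_\cZ(r):=\sup\{|Z\cap zB(r)| \mid z\in Z\in\cZ\}$.
\end{definition}

A \emph{kernel} is a finitely supported function $\kappa:G\to[0,\infty)$. We denote by $\|\kappa\|$ its norm as a convolution operator on $\ell^2(G)$. This norm is monotone, submultiplicative, invariant under $g\mapsto g^{-1}$, and bounded below by $\max\kappa$. Let $p_T$ denote the uniform probability measure on a finite set $T$. We use two theorems of Kesten \cite{Kes}:
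\begin{itemize}
\item if $1\in T$, then $\|p_T\|=1$ if and only if $\langle T\rangle$ is amenable (when $T$ is not symmetric, apply the usual criterion to $p_{T^{-1}}*p_T$);
\item if $T$ consists of $n$ free generators and their inverses, then $\|p_T\|=\sqrt{2n-1}/n$.
\end{itemize}
Set $p:=p_S$, $\rho:=\|p\|<1$ and $c_0:=1/(2|S|)$. Let $X_n=s_1\cdots s_n$ be the random walk with step $p$. Notice that $\PP(X_n=z)\leq\rho^n$ for every $z$.

\begin{definition}
The \emph{bisection function} of $G$ is
$$\bis(R):=\inf\{|\partial_{3R}A| \mid A\subset G,\ c_0\leq\PP(X_R\in A)\leq1-c_0\}.$$
\end{definition}

\begin{lemma}\label{lem:Bis}
If $\liminf_{R\to\infty}\frac1R\log\bis(R)>0$, then assertion (iii) of Theorem~\ref{thm:Main} holds.
\end{lemma}

\begin{proof}
Let $\cZ$ coarsely separate $G$, with constant $L$. Given $R$, choose $Z\in\cZ$ and two balls $xB(R)$, $yB(R)$ in distinct components of $G\setminus Z^{+L}$. Let $A$ be the component of $x$. The function $f(z):=\PP(zX_{R-1}\in A)$ equals $1$ at $x$ and $0$ at $y$, so some edge $(z,zs)$ satisfies $f(z)\leq 1/2\leq f(zs)$. Since $\PP(zX_R\in A)$ is the average of $f$ over $zS$, it belongs to $[c_0,1-c_0]$. Every edge of $\partial A$ meets $Z^{+L}$, hence
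$$\bis(R)\leq|\partial_{3R}(z^{-1}A)|\leq 2|S|\cdot|B(L)|\cdot V_\cZ(6R+2L+2).$$

Now let $w$ be the treewidth of $B(3R+1)$. One can remove at most $w+1$ vertices from this ball so that every remaining component has mass $\leq1/2$ for the law of $X_R$ \cite{RS}. If $(w+1)\rho^R\leq1/4$, some union of components has mass in $[1/4,3/4]$, so $\bis(R)\leq2|S|(w+1)$. Otherwise $w+1>\rho^{-R}/4$. In both cases $w$ is exponential in $R$.
\end{proof}

\section{Minimal cuts at infinity}\label{sec:cuts}

Here we convert a sequence of efficient bisections into an invariant family of cuts. A \emph{probability algebra} is the algebra of events of a probability space, modulo null sets. For an event $A$, we set $\delta(A):=\min(\nu(A),\nu(A^c))$.

\begin{thm}\label{thm:Cuts}
Assume that $\liminf_{R\to\infty}\frac1R\log\bis(R)=0$. Then $G$ acts by Boolean automorphisms on a probability algebra $(\fA,\nu)$, generated by a non-empty countable set $\cM\subset\fA\setminus\{0,1\}$ that is stable under $G$ and under complements, such that:
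\begin{itemize}
\item[(M1)] $\nu(A)=\sum_sp(s)\nu(s^{-1}A)$ for every $A\in\fA$;
\item[(M2)] if $A,B\in\cM$ satisfy $A\cap B\neq0$ and $A\cup B\neq1$, then $A\cap B,\,A\cup B\in\cM$;
\item[(M3)] if $A,B,C\in\cM$ satisfy $A\cap B\cap C\neq0$, then one of them is contained in the union of the other two;
\item[(M4)] for every $A\in\cM$ and every kernel with $\|\kappa\|<1$, we have $\sum_g\kappa^{*n}(g)\,\delta(gA)\to0$ as $n\to\infty$.
\end{itemize}
\end{thm}

\subsection{Weights}

Fix $1<\lambda<1/\rho$, and enumerate as $\kappa_1,\kappa_2,\ldots$ the rational-valued kernels of norm $<1$. Choose $a_i>0$ such that $q:=\lambda\rho+\sum_ia_i/(1-\|\kappa_i\|)<1$, and set
$$\Pi:=\lambda p+\sum_{i\geq1}a_i\sum_{n\geq1}\kappa_i^{*n}.$$
Since $p$ is one of the $\kappa_i$, we have $\sum_g\Pi(g)=\infty$.

Fix an integer $k\geq1$ with $e^{1/k}\leq\lambda$. The restriction $\Pi_k$ of $\Pi$ to $B(k)$ has norm $\leq q$. Its Green function $\omega=\omega_k:=\sum_{n\geq0}\Pi_k^{*n}$ therefore satisfies
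\begin{equation}\label{eq:Green}
\sum_{n\geq0}p^{*n}(z)\leq\omega(z)\leq\frac{q^{|z|/k}}{1-q}
\qquad\text{and}\qquad
\sum_{|g|\leq k}\Pi(g)\,\omega(g^{-1}z)\leq\omega(z).
\end{equation}
In particular, the function $b_g(z):=\log(\omega(g^{-1}z)/\omega(z))$ satisfies $|b_g|\leq|g|\log|S|$, whatever $k$ is. The \emph{weight} of a finite set of edges $E$ is
$$w(E):=\sum_{(z,zs)\in E}\omega(z)^{1/k}.$$

\begin{lemma}\label{lem:Super}
For every finite set of edges $E$, we have $\sum_{|g|\leq k}\Pi(g)\,w(g^{-1}E)^k\leq w(E)^k$.
\end{lemma}

\begin{proof}
By \eqref{eq:Green}, the function $g\mapsto\omega(g^{-1}z)^{1/k}$ has norm at most $\omega(z)^{1/k}$ in $L^k(G,\Pi_k)$. Sum over $E$ and apply Minkowski's inequality.
\end{proof}

\subsection{Minimisers at a finite scale}

Fix a radius $R$ with $N:=\bis(R)<\infty$. We only control cuts in a ball, so we record in an integer $t$ how much room has been used up.

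\begin{definition}
A \emph{state} is a pair $(A,t)$, with $A\subset G$ and $0\leq t\leq R$, such that $|\partial_{3R-t}A|\leq2^tN$. We set
$$P(A,t):=w(\partial_{3R-t}A),\qquad u(A,t):=P(A,t)^ke^{t/k},\qquad \nu(A,t):=\PP(X_{R-t}\in A),$$
and $\delta(A,t):=\min(\nu(A,t),1-\nu(A,t))$. The state is \emph{balanced} if $\delta(A,t)\geq c_0$.
\end{definition}

If $(A,t)$ and $(B,t)$ are states, then so is $(A^c,t)$. If moreover $t<R$, then so are $(A\cap B,t+1)$ and $(s^{-1}A,t+1)$ for $s\in S$; the latter because
\begin{equation}\label{eq:Window}
\partial_{3R-t-1}(s^{-1}A)\subset s^{-1}\partial_{3R-t}A.
\end{equation}
By definition of $N$, there is a balanced state with $t=0$. Since $u$ takes finitely many values, it attains a minimum $M$ over balanced states, say at $(A_k,t_k)$. Set $m_k:=P(A_k,t_k)$.

\begin{lemma}\label{lem:Finite}
We have $m_k\geq c_0(1-q)$ and $t_k\leq k^2\log\frac{N}{c_0(1-q)^2}$. Moreover, every state satisfies
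$$u(A,t)\geq M\,\delta(A,t).$$
\end{lemma}

\begin{proof}
With probability $\geq c_0$, the walk crosses $\partial A_k$ within $R$ steps. By \eqref{eq:Green},
$$c_0\leq\sum_{(z,zs)\in\partial_RA_k}\omega(z)\leq\frac{m_k}{1-q}.$$
Comparing with a balanced state with $t=0$ gives $m_k^ke^{t_k/k}\leq(N/(1-q))^k$, hence the bound on $t_k$.

The last assertion is clear for balanced states. Up to taking the complement, we can thus assume that $\nu(A,t)<c_0$. Consider the states $\sigma_n:=(X_n^{-1}A,t+n)$ for $0\leq n\leq R-t$. The sequence $\nu(\sigma_n)$ is a martingale, and it is multiplied by at most $|S|$ at each step. The sequence $u(\sigma_n)$ is a supermartingale, by \eqref{eq:Window}, Lemma~\ref{lem:Super}, and the inequalities $\Pi\geq\lambda p\geq e^{1/k}p$.

On the event $\{X_{R-t}\in A\}$, which has probability $\nu(A,t)$, the martingale ends at $1$. The first time it is $\geq c_0$, it is $\leq|S|c_0=1/2$, so the state is balanced and $u\geq M$. Optional stopping gives $u(A,t)\geq M\nu(A,t)$.
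\end{proof}

Assume from now on the hypothesis of Theorem~\ref{thm:Cuts}. For our fixed $k$, we can take $R$ arbitrarily large with $(\log N)/R$ arbitrarily small. Then $t_k/R$ is arbitrarily small as well. We choose $R=R_k$ so that $\tau:=t_k+k$ satisfies
$$\tau\leq R/2,\qquad 2^\tau N\frac{q^{R/k^2}}{1-q}\leq\frac1{k^2},\qquad \tau2^\tau N\rho^{R-\tau}\leq\frac1k.$$
Consequently, every state $(A,t)$ with $t\leq t_k+k$ satisfies
\begin{equation}\label{eq:Errors}
w(\partial_{3R-t}A\setminus\partial_RA)\leq k^{-2}\qquad\text{and}\qquad|\nu(A,t)-\PP(X_R\in A)|\leq k^{-1}.
\end{equation}
For the second inequality, we bounded the probability of crossing $\partial A$ between the times $R-t$ and $R$.

\subsection{Passing to the limit}

We now let $k$ vary, and take all limits along a fixed non-principal ultrafilter. Let $\cF$ be the countable Boolean algebra of sequences $F=(F_k)$ of subsets of $G$ generated by the translates of $F^0:=(A_k)$. Two disjoint elements $F,F'\in\cF$ determine a sequence of sets of edges, namely those going from $F_k$ to $F'_k$. Let $\cE$ be the Boolean ring generated by these sequences. It contains $\partial F:=(\partial F_k)$ for every $F\in\cF$.

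Let $\beta_k$ be the measure on edges giving mass $\omega_k(z)^{1/k}/m_k$ to $(z,zs)$ if $|z|\leq2R_k$, and mass zero otherwise. For $F\in\cF$, $E\in\cE$ and $g\in G$, set
\begin{align*}
\nu(F)&:=\lim\PP(X_{R_k}\in F_k), & \beta(E)&:=\lim\beta_k(E_k),\\
\phi(F)&:=\lim k\,(\beta_k(\partial F_k)-1)\in[-\infty,\infty], & c_g(E)&:=\lim\int_{E_k}b_g\,d\beta_k.
\end{align*}
As before, $\delta(F):=\min(\nu(F),\nu(F^c))$. We call $F$ \emph{tight} if $\delta(F)>0$ and $\phi(F)<\infty$.

\begin{prop}\label{prop:Limit}
The following assertions hold.
\begin{itemize}
\item[(a)] $\nu$ is a finitely additive probability measure, and $\nu(F)=\sum_sp(s)\nu(s^{-1}F)$.
\item[(b)] $\beta$ is finite-valued, additive and $G$-invariant. Each $c_g$ is additive and vanishes on $\beta$-null sets.
\item[(c)] $F^0$ is tight, and $\phi\geq\log\delta$. In particular, $\beta(\partial F)\geq1$ whenever $\delta(F)>0$, with equality if $F$ is tight.
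\item[(d)] If $F,F'$ are tight, $\nu(F\cap F')>0$ and $\nu(F\cup F')<1$, then $F\cap F'$ and $F\cup F'$ are tight, and $\phi(F\cap F')+\phi(F\cup F')\leq\phi(F)+\phi(F')$.
\item[(e)] If $F$ is tight, then so are its translates, and
$$\phi(g^{-1}F)=\phi(F)+c_g(\partial F),\qquad\sum_g\Pi(g)\,e^{\phi(g^{-1}F)}\leq e^{\phi(F)}.$$
\end{itemize}
\end{prop}

\begin{proof}
For every $F\in\cF$, there is an integer $j$ such that $(F_k,t_k+j)$ is a state for all large $k$. Thus \eqref{eq:Errors} applies, and (a) follows from the identity $\nu(A,t)=\sum_sp(s)\nu(s^{-1}A,t+1)$.

Since $m_k$ is bounded below, \eqref{eq:Errors} gives $\beta_k(\partial F_k)=P(F_k,t_k+j)/m_k+O(k^{-2})$. Hence $\phi(F^0)=0$, while $\delta(F^0)\geq c_0$. Lemma~\ref{lem:Finite} reads
$$\left(P(F_k,t_k+j)/m_k\right)^k\geq e^{-j/k}\,\delta(F_k,t_k+j),$$
and (c) follows because $x-1\geq\log x$.

Every $E\in\cE$ is contained in a finite union of sets $\partial F$. By \eqref{eq:Errors}, moving the window $|z|\leq2R_k$ by a bounded amount creates an error $O(k^{-2})$. Therefore
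\begin{equation}\label{eq:Translate}
\beta_k(g^{-1}E_k)=\int_{E_k}e^{b_g/k}\,d\beta_k+O(k^{-2}).
\end{equation}
Recall that $b_g$ is bounded independently of $k$, and notice that $E$ is covered by finitely many translates of $\partial F^0$. This gives (b), and expanding the exponential gives the first formula of (e). If $F$ is tight, then $\beta_k(\partial F_k)^k\to e^{\phi(F)}$. So Lemma~\ref{lem:Super} and \eqref{eq:Translate} give the second formula of (e) for each finite partial sum.

Finally, (d) follows from (c) and from the inequality $\one_{\partial(A\cap B)}+\one_{\partial(A\cup B)}\leq\one_{\partial A}+\one_{\partial B}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cuts}.]
Let $\fA$ be the completion of $\cF$ for the pseudo-metric $\nu(F\triangle F')$, and let $\cM$ be the image of the set of tight elements. By (a), we have $\nu(sF)\leq|S|\nu(F)$, so the action extends to $\fA$ and satisfies (M1). Property (M2) follows from (d).

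Let $F,F',F''$ be tight, and consider the four sets
$$F\cap F'\cap F'',\quad F\setminus(F'\cup F''),\quad F'\setminus(F\cup F''),\quad F''\setminus(F\cup F').$$
An edge leaving one of them belongs to at least one of $\partial F,\partial F',\partial F''$, and an edge joining two of them belongs to two. So the $\beta$-masses of their four boundaries add up to at most $3$. By (c), one of the four sets is null, which is (M3).

If $\|\kappa\|<1$, then $g\mapsto\kappa(g^{-1})$ is bounded above by some $\kappa_i$. For $F$ tight, (c) and (e) give $\sum_{n\geq1}\sum_g\kappa^{*n}(g)\delta(gF)\leq e^{\phi(F)}/a_i$, hence (M4).
\end{proof}

\section{The structure of minimal cuts}\label{sec:structure}

We keep the objects constructed in \S\ref{sec:cuts}. The \emph{sides} of $A\in\fA$ are $A$ and $A^c$. The \emph{corners} of $A$ and $B$ are the four intersections of a side of $A$ with a side of $B$. We say that $A$ and $B$ \emph{cross} if no corner is $0$, and that they are \emph{nested} otherwise.

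For $A\in\fA$, set $h_A(g):=\nu(g^{-1}A)$. By (M1), this function is harmonic, and $h_A(gs)\leq|S|h_A(g)$ for every $s\in S$.

\begin{lemma}\label{lem:Zoom}
For every $A\in\fA\setminus\{0,1\}$, we have $\sup h_A=1$ and $\inf h_A=0$. Moreover, $\delta(gA)\geq c_0$ for some $g\in G$.
\end{lemma}

\begin{proof}
By (M4), $\mathbb E\,\delta(X_n^{-1}A)\to0$ when $A\in\cM$. This property passes to Boolean combinations, since $\delta(A\cap B)\leq\delta(A)+\delta(B)$, and to limits, by (M1). So it holds throughout $\fA$. As $\mathbb E\,h_A(X_n)=\nu(A)$, the first assertion follows. For the second, take an edge with $h_A(z)\leq1/2\leq h_A(zs)$; then $h_A(z)\geq c_0$.
\end{proof}

\subsection{Amenable subgroups}

\begin{lemma}\label{lem:Semigroup}
Let $A\in\cM$, and let $\Sigma\subset G$ be a submonoid with $\inf_{g\in\Sigma}\delta(gA)>0$. Then $\Sigma$ generates an amenable subgroup.
\end{lemma}

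\begin{proof}
By (M4), every finite $T\subset\Sigma$ containing $1$ satisfies $\|p_T\|=1$, so $\langle T\rangle$ is amenable.
\end{proof}

\begin{lemma}\label{lem:Stab}
Let $C\in\fA\setminus\{0,1\}$ be a limit of members of $\cM$ contained in $C$. Then the stabiliser of $C$ is amenable.
\end{lemma}

\begin{proof}
Otherwise, the stabiliser contains a finite symmetric set $T\ni1$ with $\|p_T\|<1$. Choose $A\in\cM$, contained in $C$ and so close to it that $tA\cap A\neq0$ for every $t\in T$.

For $t_1,\ldots,t_n\in T$, the union $A\cup t_1A\cup\cdots\cup t_1\cdots t_nA$ lies in $C$, so it belongs to $\cM$ by (M2). All these unions contain $A$. By repeated use of (M3), two of them cover all the others. So there is a set $Q\subset\langle T\rangle$ with $|Q|\leq2n+2$ such that $hA\subset\bigcup_{x\in Q}xA$ for every $h\in T^n$. In other words, $\one_A\leq\sum_{x\in Q}\one_{h^{-1}xA}$. Averaging over $h$ gives
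$$\one_A\leq\sum_g\kappa(g)\one_{gA},\qquad\text{where }\kappa:=p_T^{*n}*\one_Q.$$
Fix $n$ so large that $\|\kappa\|\leq(2n+2)\|p_T\|^n<1$. For $g\in\langle T\rangle$ we have $gA\subset C$, hence $\delta(gA)\geq\nu(gA)\nu(C^c)$. Iterating the previous inequality, we get
$$\nu(A)\nu(C^c)\leq\sum_g\kappa^{*j}(g)\,\delta(gA)\quad\text{for every }j\geq1,$$
which contradicts (M4).
\end{proof}

\subsection{Gaps and circles}

The next lemma is a form of the classical description of crossing minimal cuts \cite{DKL,CE}.

\begin{lemma}\label{lem:Cycle}
Let $A_1,\ldots,A_n\in\cM$, with $n\geq2$, have a connected crossing graph. The set $V$ of atoms of the algebra they generate can be arranged along a cycle so that the unions of atoms belonging to $\cM$ are exactly the proper non-empty intervals.
\end{lemma}

\begin{proof}
We view unions of atoms as subsets of $V$, and call \emph{members} those in $\cM$.

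First, every $U\subset V$ with $2\leq|U|\leq|V|-2$ is crossed by some $A_i$. Indeed, otherwise each $A_i$ has a side in $U$ or in $V\setminus U$. By connectedness the same alternative holds for all $i$, and then the other set is a single atom.

Join two atoms by an edge if they form a member. We prove by induction that every member $U$ with $|U|\leq|V|-2$ is connected. If $|U|\geq2$, then by (M2) it is the disjoint union of two members $U_1,U_2$. Let $W\subset U$ be a minimal member meeting both. Every member crossing $W$ cuts it into two smaller members, which must be $W\cap U_1$ and $W\cap U_2$. Suppose that $|W\cap U_1|\geq2$, and let $A_i$ cross $W\cap U_1$. Then $A_i$ does not cross $W$, so one of its sides is properly contained in $W$. This side meets $U_1$ and $U_2$, contradicting minimality. The same applies to $U_2$, so $W$ is an edge between $U_1$ and $U_2$.

The four sides of two crossing members being connected, our graph is connected and is not a path. By (M3), it has degree at most two. So it is a cycle, and members are intervals. The converse follows from (M2).
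\end{proof}

A \emph{class} is an equivalence class for the relation on $\cM$ generated by crossing and by taking complements. A \emph{gap} of a class $\cW$ is an atom of the complete subalgebra generated by $\cW$, that is, a non-zero intersection of one side of each member of $\cW$.

\begin{lemma}\label{lem:TwoClasses}
Two distinct classes $\cW,\cW'$ have respective gaps $X,X'$ with $X\cup X'=1$.
\end{lemma}

\begin{proof}
Given $A\in\cW$ and $B\in\cW'$, exactly one corner is zero, say $A^-\cap B^-$. The side $A^-$ does not change if $B$ is replaced with a member crossing it, since otherwise these two members would have disjoint sides. So $A^-$ does not depend on $B$; similarly, $B^-$ does not depend on $A$. The complements $X$ of $\bigcup_AA^-$ and $X'$ of $\bigcup_BB^-$ are the required gaps.
\end{proof}

\begin{prop}\label{prop:Gaps}
Let $\cN_0$ be the set of all gaps and their complements, and let $\cN$ be its closure in $\fA\setminus\{0,1\}$. Then:
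\begin{itemize}
\item[(a)] the elements of $\cN$ are pairwise nested and have amenable stabilisers;
\item[(b)] if infinitely many elements of $\cN$ lie between two elements $C_1\subset C_2$ of $\cN$, then some $A\in\cM$ satisfies $C_1\subset A\subset C_2$.
\end{itemize}
\end{prop}

\begin{proof}
Distinct gaps of a class are disjoint. With the notation of Lemma~\ref{lem:TwoClasses}, every gap of $\cW$ has a side in $X^c$, and every gap of $\cW'$ has a side in $(X')^c\subset X$. So $\cN_0$, and hence $\cN$, is nested.

Let $Y_1\subsetneq Y_2\subsetneq Y_3$ belong to $\cN_0$. We claim that a member of $\cM$ lies between $Y_1$ and $Y_3$. Up to taking complements, $Y_2$ is a gap of a class $\cW$. We have just seen that one side of $Y_3$ lies in a gap $X$ of $\cW$. This side must be $Y_3^c$, and $X\neq Y_2$. So some $A\in\cW$ contains $Y_2$ and is disjoint from $X$, which proves the claim.

By nestedness, an element of $\cN$ close enough to $C\in\cN$ is comparable with $C$, and satisfies any given strict inclusion that $C$ satisfies. So the claim implies (b). It also implies that every $C\in\cN\setminus\cN_0$ is a monotone limit of members of $\cM$. The same is true of a gap: either its class is reduced to $\{A,A^c\}$, or it is a decreasing limit of atoms as in Lemma~\ref{lem:Cycle}. In every case, Lemma~\ref{lem:Stab} applies to $C$ or to $C^c$.
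\end{proof}

\begin{prop}\label{prop:NoGap}
Assume that there is no gap. Then $(\fA,\nu)$ identifies with the Lebesgue algebra of $\mathbb S^1=\mathbb R/\mathbb Z$, so that $\cM$ is the set of arcs with distinct endpoints in a countable dense set $\cD$. The action of $G$ comes from an action by homeomorphisms, which has no global fixed point.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:TwoClasses}, $\cM$ is a single class, and $\fA$ has no atom. Exhaust $\cM$ by finite families with connected crossing graphs. The cyclic partitions given by Lemma~\ref{lem:Cycle} refine one another, the intervals of each one are intervals of the next, and their mesh tends to zero. This gives the identification. An element of $G$ preserves $\cM$, hence adjacency in these partitions, and it distorts $\nu$ boundedly. So it is induced by a homeomorphism.

Suppose that $G$ fixes a point. We use an argument from \c ite{DKNP}. The orientation-preserving subgroup $G^+$ acts on $[0,1]$ by increasing homeomorphisms. The law $p^+$ of the first return of the walk to $G^+$ is symmetric and generating, and (M1) gives $\sum_gp^+(g)\,g^{-1}(x)=x$ for every $x$. By Young's inequality,
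$$\int_0^x\left(g(y)+g^{-1}(y)\right)dy\geq x^2,$$
with equality only if $g(x)=x$. Averaging over $p^+$ gives equality, so $G^+$ acts trivially. This contradicts Lemma~\ref{lem:Zoom}.
\end{proof}

In the situation of Proposition~\ref{prop:NoGap}, a \emph{chord} is a pair of distinct points of $\mathbb S^1$. Two chords are \emph{linked} if their four endpoints are distinct and alternate. A \emph{lamination} is a non-empty closed set of pairwise unlinked chords.

\section{Actions on real trees}\label{sec:trees}

We now deal with all the cases where a nested family is available.

\begin{thm}\label{thm:Tree}
Assume either that there is a gap, or that there is no gap and $G$ preserves a lamination. Then assertion (i) of Theorem~\ref{thm:Main} holds.
\end{thm}

\subsection{Nested families of walls}

A \emph{wall} is a partition of $G$ into two non-empty \emph{sides}. The product topology on $2^G$ makes the set of walls a locally compact, totally disconnected space. Two walls are \emph{nested} if they have disjoint sides. A wall lies \emph{between} two others if one can choose sides with $W_1\subset W\subset W_2$.

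\begin{definition}
A \emph{wall system} is a non-empty closed $G$-invariant set $\cK$ of pairwise nested walls, with amenable stabilisers, such that each side of each wall contains a translate of every finite subset of $G$.
\end{definition}

We denote by $[x,y]$ the set of walls of $\cK$ separating $x$ and $y$. More generally, given a finite $Q\subset G$, a \emph{$Q$-cylinder} is a non-empty set consisting of all the walls of $\cK$ that induce a given non-trivial partition of $Q$. Cylinders are compact open sets and form a basis of the topology. By nestedness, a cylinder is totally ordered; it has two extreme walls; and it contains every wall of $\cK$ lying between two of its elements.

Every orbit meets the compact open set $K:=\bigcup_{s\in S}[1,s]$. So every wall system contains a minimal one, by Zorn's lemma.

\begin{lemma}\label{lem:Measured}
If a wall system carries a non-zero $G$-invariant Radon measure $\mu$, then assertion (i) of Theorem~\ref{thm:Main} holds.
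\end{lemma}

\begin{proof}
Walls being nested, the invariant pseudo-metric $d(x,y):=\mu([x,y])$ satisfies the four-point condition. So $G$ acts isometrically on a real tree spanned by the image of $(G,d)$; see \cite{Chi}.

Take $x,y$ with $d(x,y)>0$. Let $W\ni y$ be the side of the last wall of $[x,y]$, and choose $g$ with $gx,gy\in W$. Every wall of $[x,y]$ separates $x$ from both $gx$ and $gy$, hence
$$d(x,gx)+d(x,gy)\geq2d(x,y)+d(gx,gy)=3d(x,y).$$
Thus $d$ is unbounded, and there is no global fixed point.

Let $I$ be a non-degenerate arc. Up to shrinking it, it lies on the segment between two points $x,y\in G$. The projection of $z\in G$ to this segment is at distance $f(z):=\mu([x,y]\cap[x,z])$ from $x$. If $r$ is the distance from $x$ to an interior point of $I$, then the pointwise stabiliser of $I$ preserves $\{f\geq r\}$. If $f(z)\geq r$, then the side containing $z$ of the last wall of $[x,y]\cap[x,z]$ lies in $\{f\geq r\}$. So $\{f\geq r\}$ is the union of a chain of sides of walls of $[x,y]$. By compactness it is a side of a wall, and its stabiliser is amenable.
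\end{proof}

\begin{lemma}\label{lem:Contract}
Let $\cK$ be a minimal wall system without non-zero invariant Radon measure. There is an infinite cylinder $J$ such that every non-empty open subset of $\cK$ contains a translate of $J$.
\end{lemma}

\begin{proof}
If $\cK$ had an isolated point, it would be discrete by minimality and would carry the counting measure. So all cylinders are infinite.

Consider the subspace of $C(K)$ spanned by the functions $\one_U-\one_{gU}$, where $U$ and $gU$ are clopen subsets of $K$. A probability measure vanishing on it would extend to an invariant Radon measure on $\cK$. By the Hahn--Banach theorem, this subspace therefore contains a strictly positive function $\sum_it_i(\one_{U_i}-\one_{g_iU_i})$. We can assume that $t_i>0$, by exchanging $U_i$ and $g_iU_i$ when needed. After adding terms with $g_i=1$ and rescaling, we get
$$\sum_it_i\one_{U_i}=1\qquad\text{and}\qquad\sum_it_i\one_{g_iU_i}\leq\theta<1\qquad\text{on }K.$$
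Fix a finite set $Q\supset S$ such that every $U_i$ is a union of $Q$-cylinders.

\begin{claim}\label{claim:Extreme}
Let $U$ be a $Q'$-cylinder, with $Q'\supset S$. A cylinder $J'\subset K$ that meets $U$ is contained in $U$ or contains an extreme wall of $U$.
\end{claim}

Indeed, take a wall of $J'\cap U$ and a wall of $J'\setminus U$, with sides $W_1\subset W_2$. Let $W$ be the largest side of a wall of $U$ having the same trace on $Q'$ as $W_1$. Then $\emptyset\neq W\cap Q'\subsetneq W_2\cap Q'\neq Q'$, so nestedness gives $W_1\subset W\subset W_2$. This proves the claim.

Given a cylinder $J\subset K$, define a random sequence of translates as follows. Start with $J_0=J$. If $J_n$ is contained in a $Q$-cylinder, choose an index $i$ with $U_i\supset J_n$, with probability $t_i$, and set $J_{n+1}:=g_iJ_n$. Otherwise, stop. By induction, any given wall belongs to $J_n$ with probability at most $\theta^n$.

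By Claim~\ref{claim:Extreme}, the process stops at time $n$ with probability at most $C\theta^n$, where $C$ is twice the number of $Q$-cylinders. Choose $n_0$ with $C\sum_{n\geq n_0}\theta^n<1$, and then choose $J$ over a finite set so large that the process cannot stop before time $n_0$. With positive probability, it never stops. By the Borel--Cantelli lemma, there is thus an infinite sequence $(J_n)$ of translates of $J$ in $K$ such that each extreme wall of each cylinder belongs to only finitely many $J_n$.

Pick a wall in each $J_n$, and an accumulation point of these walls. By Claim~\ref{claim:Extreme}, every neighbourhood of this point contains some $J_n$. We conclude by minimality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Tree}}

If there is a gap, let $\cN$ be the family given by Proposition~\ref{prop:Gaps}. Otherwise, let $\cN$ be the set of arcs bounded by the chords of the invariant lamination. In both cases, $\cN$ is non-empty, closed in $\fA\setminus\{0,1\}$, nested, and stable under $G$ and complements. Its elements have amenable stabilisers, by Proposition~\ref{prop:Gaps} or Lemma~\ref{lem:Stab}.

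We call $\{h_C>1/2\}$ and $\{h_C\geq1/2\}$ the \emph{realisations} of $C\in\cN$. If a realisation of $C$ is contained in a realisation of $C'$, then $C\subset C'$: otherwise, Lemma~\ref{lem:Zoom} would give a point where $h_{C\setminus C'}>1/2$. In particular, a realisation determines $C$.

\begin{lemma}
The realisations of the elements of $\cN$ are the sides of a wall system.
\end{lemma}

\begin{proof}
The set of realisations is stable under $G$ and complements, and its elements have amenable stabilisers. If $C\subsetneq C'$, then $h_C<h_{C'}$ everywhere; this gives nestedness. By Lemma~\ref{lem:Zoom} and the inequality $h_{C^c}(gs)\leq|S|h_{C^c}(g)$, every realisation contains arbitrarily large balls.

To prove closedness, consider a convergent sequence of realisations of elements $C_n$, all containing some $x$ and missing some $y$. The $C_n$ are then pairwise comparable. After extraction, the sequence $(C_n)$ is constant or strictly monotone. In the second case, its limit $C$ satisfies $h_C(x)\geq1/2\geq h_C(y)$, so $C\in\cN$. The realisations converge to $\{h_C>1/2\}$ if the sequence increases, and to $\{h_C\geq1/2\}$ if it decreases.
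\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tree}.]
Let $\cK$ be a minimal subsystem of this wall system. By Lemma~\ref{lem:Measured}, we can assume that it has no non-zero invariant Radon measure. Let $J$ be given by Lemma~\ref{lem:Contract}, and let $L$ be the subgroup generated by the monoid $\Sigma:=\{g\mid gJ\subset J\}$.

\begin{claim}\label{claim:L}
We have $L\neq G$. Moreover, either $L$ is amenable, or no three walls of $L\cdot J$ have pairwise disjoint sides.
\end{claim}

The extreme walls of $J$ realise two elements $C_1\subset C_2$ of $\cN$, with infinitely many others in between. Suppose first that some $A\in\cM$ lies between $C_1$ and $C_2$. Then, for every $g\in\Sigma$, a side of $gA$ does as well. So $L$ is amenable by Lemma~\ref{lem:Semigroup}, and $L\neq G$.

If there is no such $A$, then we are in the case of a lamination by Proposition~\ref{prop:Gaps}(b), and the arcs $C_1,C_2$ have a common endpoint $\xi$. All the chords corresponding to $J$ end at $\xi$, so $L$ fixes $\xi$. Hence $L\neq G$ by Proposition~\ref{prop:NoGap}. Since three arcs ending at $\xi$ cannot be pairwise disjoint, the claim is proved.

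If $gJ\cap J\neq\emptyset$, then this open set contains some $hJ$. Both $h$ and $g^{-1}h$ belong to $\Sigma$, so $g\in L$. As the translates of $J$ cover $\cK$, giving the colour $gL$ to the walls of $gJ$ defines an equivariant and locally constant colouring of $\cK$.

Declare two walls of $\cK$ equivalent if they have the same colour as all the walls of $\cK$ between them. This relation is transitive, since a wall between $W$ and $W''$ lies between $W$ and $W'$ or between $W'$ and $W''$. Call its classes \emph{blocks}. Blocks are open, hence closed, and each $[x,y]$ meets finitely many of them. There are at least two, because $L\neq G$.

Let $\cB\neq\cB'$ be two blocks. No wall of $\cB$ lies between two walls of $\cB'$. So each wall of $\cB$ has a side containing a side of every wall of $\cB'$. Let $Y(\cB,\cB')\subset G$ be the intersection of these sides. Then
$$Y(\cB,\cB')\cup Y(\cB',\cB)=G,$$
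and, for a fixed $\cB$, the sets $Y(\cB,\cdot)$ are pairwise equal or disjoint. As in the proof of Proposition~\ref{prop:Gaps}, it follows that the walls defined by all these sets are pairwise nested. Each of their sides contains a side of a wall of $\cK$.

If $Y(\cB,\cB')$ separates $x$ and $y$, then $\cB$ meets $[x,y]$, and there are at most two possibilities for this set once $\cB$ is fixed. So our new family of walls is closed and discrete. For the same reason, the stabiliser of $Y=Y(\cB,\cB')$ has a finite-index subgroup $H$ that preserves $\cB$. This subgroup lies in a conjugate of $L$.

If $L$ is amenable, then so is $H$. Otherwise, consider the sides of walls of $\cB$ that are disjoint from $Y$ and maximal for this property. There is at least one, since the walls of $\cB$ between a given wall of $\cB$ and a given wall of $\cB'$ form a compact chain. They are pairwise disjoint, so there are at most two by Claim~\ref{claim:L}. Hence $H$ virtually stabilises a wall of $\cK$, and is amenable again.

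Thus the sets $Y(\cB,\cB')$ define a discrete wall system, and Lemma~\ref{lem:Measured} applies to its counting measure.
\end{proof}

\section{Actions on the circle}\label{sec:circle}

It remains to handle the circular case in the absence of an invariant lamination.

\begin{thm}\label{thm:Circle}
Assume that there is no gap and that $G$ preserves no lamination. Then the orientation-preserving subgroup of the image of $G$ in $\mathrm{Homeo}(\mathbb S^1)$ is conjugate to a discrete subgroup of $\mathrm{PSL}_2(\mathbb R)$.
\end{thm}

\subsection{An invariant current}

A \emph{current} is a symmetric Radon measure on the complement of the diagonal in $\mathbb S^1\times\mathbb S^1$. To construct one, we return to the data $\phi$, $\beta$, $c_g$ of Proposition~\ref{prop:Limit}.

\begin{prop}\label{prop:Current}
If there is no gap, then $G$ preserves a non-zero current.
\end{prop}

Every tight $F\in\cF$ represents an arc with endpoints in $\cD$. We first divide $\partial F$ between these endpoints. Elements of $\cE$ are considered up to $\beta$-null sets.

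\begin{lemma}\label{lem:Halves}
One can associate equivariantly to every tight $F$, with endpoints $a$ and $c$, a decomposition $\partial F=H(F,a)\sqcup H(F,c)$ in $\cE$, unchanged if $F$ is replaced with $F^c$, with the following property. If $F,F'$ are tight and cross, and if one of their corners $F''$ has the endpoint $a$, then $H(F'',a)=H(F,a)$.
\end{lemma}

\begin{proof}
Let $F,F'$ be tight and crossing. Their four corners are tight, so all six boundaries have $\beta$-mass $1$. An edge of $\partial F\cup\partial F'$ lies in the boundaries of exactly two corners, so $\beta(\partial F\cup\partial F')=2$ and $\beta(\partial F\cap\partial F')=0$. Thus $\partial F$ splits into its edges inside $F'$ and its edges outside $F'$, and similarly for $\partial F'$. The boundary of each corner consists of one part of $\partial F$ and one part of $\partial F'$. Hence the four parts have mass $1/2$.

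Define $H(F,a)$ as the set of edges of $\partial F$ inside $F'$, where $F'$ is any tight element that crosses $F$ and whose arc contains $a$. The intersection of two possible choices for $F'$ is a third one, by Proposition~\ref{prop:Limit}(d), and all three give sets of mass $1/2$. So $H(F,a)$ does not depend on the choice.

Finally, $H(F,a)$ is contained in $\partial F''$. Computing both $H(F,a)$ and $H(F'',a)$ with the same small arc around $a$ shows that the first is contained in the second. They have the same mass, so they agree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Current}.]
A \emph{marked point} is a pair $\hat a=(a,H(F,a))$, where $a$ is an endpoint of a tight element $F$.

Any two marked points $\hat a,\hat c$ with $a\neq c$ are the two marked endpoints of some tight element. Indeed, take tight elements having $\hat a$ and $\hat c$ respectively as a marked endpoint. By passing to a corner with a suitable arc, we can move the other endpoint of each one to any other point of $\cD$, without changing $\hat a$ or $\hat c$. So we can assume that they cross, and then one of their corners is as required.

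Let $\phi(\hat a,\hat c)$ be the infimum of $\phi(F)$ over these tight elements $F$. By Proposition~\ref{prop:Limit}(c) and (e),
\begin{gather}
\log d_{\mathbb S^1}(a,c)\leq\phi(\hat a,\hat c)<\infty,\label{eq:Lower}\\
\phi(g^{-1}\hat a,g^{-1}\hat c)=\phi(\hat a,\hat c)+c_g(\hat a)+c_g(\hat c),\label{eq:Cocycle}
\end{gather}
where $c_g(\hat a):=c_g(H(F,a))$. For marked points above four distinct points $a,b,c,d$ in cyclic order, set
$$[\hat a,\hat b;\hat c,\hat d]:=\phi(\hat a,\hat c)+\phi(\hat b,\hat d)-\phi(\hat b,\hat c)-\phi(\hat a,\hat d).$$
We think of it as the mass of the box $[a,b]\times[c,d]$. It is symmetric in the two factors, and additive when one of them is subdivided at a marked point. It is $G$-invariant by \eqref{eq:Cocycle}. It is non-negative by Proposition~\ref{prop:Limit}(d) and Lemma~\ref{lem:Halves}, applied to tight elements representing $[a,c]$ and $[b,d]$.

Choose one marked point above each point of $\cD$. By Riemann sums, the masses of the boxes define a positive functional on compactly supported continuous functions, hence a current $\fc$. The mass of a box lies between the $\fc$-measures of its interior and of its closure. By additivity and positivity, the mass of a box is at most the mass of any box containing it in its interior, whatever the markings of the two boxes are. So $\fc$ does not depend on our choice, and is $G$-invariant.

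Suppose that $\fc=0$. Then all the boxes have zero mass, for all markings. So, above any four distinct points, in any order,
$$\phi(\hat a,\hat c)=\phi(\hat a,\hat b)+\phi(\hat c,\hat d)-\phi(\hat b,\hat d).$$
Fix four marked points at pairwise distances $>1/5$. Given $\hat a$ and $\hat c$, we can choose $\hat b,\hat d$ among them at distance $\geq1/10$ from $a$ and $c$. By \eqref{eq:Lower}, $\phi(\hat a,\hat c)$ is then bounded below uniformly. In particular, $\phi(g^{-1}F^0)$ is bounded below independently of $g$. Since $\sum_g\Pi(g)=\infty$, this contradicts Proposition~\ref{prop:Limit}(e).
\end{proof}

\subsection{The convergence property}

We work under the assumptions of Theorem~\ref{thm:Circle}, and fix a non-zero invariant current $\fc$. For a chord $\{a,b\}$, let $\ell(a,b):=\fc((a,b)\times(b,a))$ be the mass of the chords linked with it.

\begin{lemma}\label{lem:Infinite}
For every chord, $\ell(a,b)=\infty$.
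\end{lemma}

\begin{proof}
The function $\ell$ is invariant and lower semicontinuous. By Lemma~\ref{lem:Zoom}, every orbit of chords meets a fixed compact set. So $\ell$ attains its infimum, which we suppose finite. Let $\Lambda$ be the set of minimising chords.

For $a,b,c,d$ in cyclic order, checking chord by chord gives
\begin{equation}\label{eq:Quad}
\ell(a,b)+\ell(c,d)+2\,\fc((b,c)\times(d,a))\leq\ell(a,c)+\ell(b,d).
\end{equation}
So the four sides of a quadrilateral whose diagonals belong to $\Lambda$ also belong to $\Lambda$.

Consider a component of the linking graph of $\Lambda$, and its set of endpoints $V$. We claim that any two points of $V$ form a chord of $\Lambda$. Indeed, suppose that a finite set $V_0$ has this property, and that $\{x,y\}\in\Lambda$ is linked with a pair from $V_0$. Then every point of $V_0\setminus\{x,y\}$ belongs to such a pair, so $V_0\cup\{x,y\}$ has the property as well. The claim follows by induction.

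If $V$ is dense, then \eqref{eq:Quad} shows that $\fc=0$. So $V$ is not dense. Call the chords bounding the components of $\mathbb S^1\setminus\overline V$ the \emph{boundary chords} of our component. By connectedness, a chord linked with no chord of a component leaves all the endpoints of that component weakly on one side. Applying this twice, we see that the boundary chords of a component are linked neither with the chords nor with the boundary chords of another one. So the closure of the orbit of a boundary chord is an invariant lamination, a contradiction.
\end{proof}

A group of homeomorphisms of $\mathbb S^1$ has the \emph{convergence property} if every sequence has a subsequence $(g_n)$ of one of two kinds: either $g_n$ converges uniformly to a homeomorphism; or there are points $x,y$ such that $g_n\to x$ locally uniformly outside $y$, and $g_n^{-1}\to y$ locally uniformly outside $x$.

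\begin{lemma}\label{lem:Convergence}
The orientation-preserving subgroup $G^+$ acts with the convergence property.
\end{lemma}

\begin{proof}
By Helly's selection theorem, we can assume that lifts of $g_n$ converge pointwise to a non-decreasing map $f:\mathbb R\to\mathbb R$ with $f(x+1)=f(x)+1$.

Suppose that $f$ is constant, equal to $c$, on a maximal open interval $(a,b)$ with $0<b-a<1$. Let $I\subset(a,b)$ and $J\subset(b,a+1)$ be compact intervals. In $\mathbb S^1$, the arcs $g_nI$ shrink to $c$, while the arcs $g_nJ$ eventually stay in a compact arc $J^*$ that misses $c$. Therefore
$$\fc\left((I\setminus\{g_n^{-1}c\})\times J\right)\leq\fc\left((g_nI\setminus\{c\})\times J^*\right)\longrightarrow0.$$
So the finite measure $\fc(\,\cdot\times J)$ on $I$ is carried by at most one point. Letting $I$ and $J$ grow, we find $x\in(a,b)$ such that $\ell(a,b)=\fc(\{x\}\times(b,a+1))$. This is finite, contradicting Lemma~\ref{lem:Infinite}.

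Thus $f$ is either constant on an open interval of length one, which gives a subsequence of the second kind, or strictly increasing. In the latter case $f$ is continuous, since a jump would give an interval as above for the sequence $(g_n^{-1})$. So $f$ is a homeomorphism and the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Circle}.]
A group of orientation-preserving homeomorphisms of the circle with the convergence property is conjugate into $\mathrm{PSL}_2(\mathbb R)$. This is due to Tukia, Gabai, and Casson--Jungreis \cite{Tuk,Gab,CJ} for discrete groups, and to Hinkkanen \cite{Hin} for non-discrete groups.

The kernel of our action is amenable by Lemma~\ref{lem:Semigroup}. So the image of $G^+$ is non-amenable, hence discrete or dense in $\mathrm{PSL}_2(\mathbb R)$. We exclude density by an argument in the spirit of \cite{CG}.

Let $U$ be a compact symmetric neighbourhood of the identity in $\mathrm{PSL}_2(\mathbb R)$, and let $\mathcal C$ be the compact set of arcs with $\delta\geq c_0/2$. By Lemma~\ref{lem:Zoom} and compactness, there is a finite set $Q\subset G$ such that every arc of $U\cdot\mathcal C$ is sent into $\mathcal C$ by some element of $Q$.

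A dense subgroup of $\mathrm{PSL}_2(\mathbb R)$ contains a dense non-abelian free subgroup \cite{BG}. The commutator subgroup of the latter is dense and free of infinite rank. By connectedness of $\mathrm{PSL}_2(\mathbb R)$, it is generated by its intersection with $U$. For every $n$, this intersection thus contains $n$ elements that are independent in the abelianisation, and these generate a free group of rank $n$. Let $T\subset G$ consist of lifts of such elements and of their inverses.

For $n$ large, the kernel $\kappa:=\one_Q*p_T$ has norm $<1$. On the other hand, for every $A\in\mathcal C$, the set $\{g\mid gA\in\mathcal C\}$ has $\kappa$-mass $\geq1$. By induction, it has $\kappa^{*j}$-mass $\geq1$ for every $j$. Taking $A\in\mathcal C\cap\cM$ contradicts (M4).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
Assume that (iii) fails. By Lemma~\ref{lem:Bis}, the construction of \S\ref{sec:cuts} applies. If there is a gap or an invariant lamination, Theorem~\ref{thm:Tree} gives (i).

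Otherwise, let $N$ be the kernel of the action on the circle, which is amenable. By Theorem~\ref{thm:Circle}, $G/N$ is virtually a finitely generated non-elementary Fuchsian group. So it is either virtually a closed surface group, which gives (ii), or virtually free. In the latter case, it acts on a simplicial tree with finite stabilisers and without global fixed point, which gives (i).
\end{proof}

\section{Applications}

We conclude by deriving the corollaries stated in the introduction.

\subsection{Finitely presented groups}

We use the following theorem of Bestvina and Feighn \cite[Theorem~9.5]{BF}. If a finitely presented group has a non-trivial, minimal, and stable action on a real tree, then either the tree is a line, or the group splits over an $E$-by-cyclic subgroup, where $E$ fixes an arc. Stability holds as soon as arc-stabilisers satisfy the ascending chain condition.

\begin{proof}[Proof of Corollary~\ref{cor:FP}.]
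The implication $(a)\Rightarrow(b)$ is clear. If (c) holds, then the edge-group coarsely separates the finite-index subgroup, hence $G$; see \cite{BGT1}. It has subexponential growth by assumption, so (a) holds.

Assume (b). Then assertion (iii) of Theorem~\ref{thm:Main} fails. In case (ii), an essential simple closed curve on the surface provides the splitting required in (c). In case (i), consider the minimal subtree. It is not a line, since $G$ would then be amenable. An ascending union of amenable subgroups is amenable, hence finitely generated, so the action is stable. Therefore $G$ splits over an amenable subgroup.
\end{proof}

In a group hyperbolic relative to finitely generated virtually nilpotent subgroups, amenable subgroups are virtually cyclic or parabolic, and the peripheral subgroups are undistorted \cite{Osi}. In a CAT(0) group, amenable subgroups are virtually abelian \cite{AB}, hence finitely generated and undistorted \cite[Chapter~II.7]{BH}. So Corollary~\ref{cor:FP} applies to the non-amenable groups in both classes.

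Infinite virtually abelian groups satisfy (a), (b) and (c), and finite groups satisfy none of them. Thus the three assertions are equivalent for all CAT(0) groups. In particular, virtually splitting over a virtually abelian subgroup is a quasi-isometry invariant among CAT(0) groups.

\subsection{Graph products}

\begin{proof}[Proof of Corollary~\ref{cor:GP}.]
Set $G:=\Gamma\mathcal G$. If $\Gamma$ is complete, then $G$ is infinite of subexponential growth, and the family of its spheres separates it coarsely. If a complete subgraph separates $\Gamma$, then $G$ splits over a retract of subexponential growth, which separates it coarsely.

Assume that we are in neither case. Then every vertex $v$ has two non-adjacent neighbours. So the vertex-group $G_v$ commutes with a free product of two infinite groups, which is non-amenable. It suffices to exclude assertions (i) and (ii) of Theorem~\ref{thm:Main}.

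In case (ii), $G$ acts with amenable kernel on the boundary circle of $G/N$, and its image is a discrete convergence group. An element of such a group with a non-elementary centraliser fixes infinitely many points, so it is trivial. Thus every $G_v$ acts trivially, which is absurd.

In case (i), the centraliser of a loxodromic element is amenable, as it acts by translations on the axis with amenable kernel. So all the elements of $G_v$ are elliptic. Being finitely generated, $G_v$ has a non-empty fixed subtree $T_v$. If $u$ and $v$ are adjacent, then $G_u$ and $G_v$ commute, so $T_u\cap T_v\neq\emptyset$. As there is no global fixed point, Helly's property gives vertices $u,w$ with $T_u\cap T_w=\emptyset$.

Each $T_v$ meets the bridge between $T_u$ and $T_w$ in a closed, possibly empty, segment. Choose a point $x$ in the interior of the bridge that is an endpoint of none of these segments, and set $\Lambda:=\{v\mid x\in T_v\}$. The groups $G_v$, for $v\in\Lambda$, fix a common arc. So they generate an amenable subgroup, and $\Lambda$ is complete. For $v\notin\Lambda$, the subtree $T_v$ lies in one component of the complement of $x$, and adjacent vertices give the same component. So $\Lambda$ separates $u$ from $w$, a contradiction.
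\end{proof}

\subsection{Groups with few actions on trees}

\begin{proof}[Proof of Corollary~\ref{cor:T}.]
An infinite group with property (T) is non-amenable, fixes a point whenever it acts isometrically on a real tree, and has no finite-index subgroup surjecting onto $\mathbb Z$ \cite{HV}. So (i) and (ii) fail.

Now let $G$ be non-amenable without non-abelian free subgroups. Assertion (ii) clearly fails. In case (i), a subgroup $G_0$ of index at most two fixes an end of the tree \cite{Chi}. Every finitely generated subgroup of $[G_0,G_0]$ then fixes a ray, so it is amenable. Hence $G$ is amenable, a contradiction.
\end{proof}

\addcontentsline{toc}{section}{References}
{\footnotesize
\begin{thebibliography}{DKNP13}
\setlength{\parskip}{0pt}
\bibitem[AB98]{AB} S.~Adams and W.~Ballmann. Amenable isometry groups of Hadamard spaces. \emph{Math. Ann.}, 312, 1998.
\bibitem[BF95]{BF} M.~Bestvina and M.~Feighn. Stable actions of groups on real trees. \emph{Invent. Math.}, 121, 1995.
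\bibitem[BG03]{BG} E.~Breuillard and T.~Gelander. On dense free subgroups of Lie groups. \emph{J. Algebra}, 261, 2003.
\bibitem[BGT24]{BGT1} O.~Bensaid, A.~Genevois, and R.~Tessera. Coarse separation and large-scale geometry of wreath products. arXiv:2401.18025.
\bibitem[BGT26a]{BGT2} O.~Bensaid, A.~Genevois, and R.~Tessera. Coarse separation and splittings in hyperbolic groups. arXiv:2603.17852.
\bibitem[BGT26b]{BGT3} O.~Bensaid, A.~Genevois, and R.~Tessera. Coarse separation and splittings in right-angled Artin groups. arXiv:2603.24706.
\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\bibitem[BST12]{BST} I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar. On the separation profile of infinite graphs. \emph{Groups Geom. Dyn.}, 6, 2012.
\bibitem[CE80]{CE} W.~Cunningham and J.~Edmonds. A combinatorial decomposition theory. \emph{Canad. J. Math.}, 32, 1980.
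\bibitem[CG85]{CG} Y.~Carri\`ere and \'E.~Ghys. Relations d'\'equivalence moyennables sur les groupes de Lie. \emph{C. R. Acad. Sci. Paris}, 300, 1985.
\bibitem[Chi01]{Chi} I.~Chiswell. \emph{Introduction to $\Lambda$-trees}. World Scientific, 2001.
\bibitem[CJ94]{CJ} A.~Casson and D.~Jungreis. Convergence groups and Seifert fibered 3-manifolds. \emph{Invent. Math.}, 118, 1994.
\bibitem[DKL76]{DKL} E.~Dinitz, A.~Karzanov, and M.~Lomonosov. On the structure of a family of minimal weighted cuts in a graph. In \emph{Studies in Discrete Optimization}. Nauka, 1976.
\bibitem[DKNP13]{DKNP} B.~Deroin, V.~Kleptsyn, A.~Navas, and K.~Parwani. Symmetric random walks on $\mathrm{Homeo}^+(\mathbb R)$. \emph{Ann. Probab.}, 41, 2013.
\bibitem[DS00]{DS} M.~Dunwoody and E.~Swenson. The algebraic torus theorem. \emph{Invent. Math.}, 140, 2000.
\bibitem[Dun82]{Dun} M.~Dunwoody. Cutting up graphs. \emph{Combinatorica}, 2, 1982.
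\bibitem[EP14]{EP} A.~Evangelidou and P.~Papasoglu. A cactus theorem for end cuts. \emph{Internat. J. Algebra Comput.}, 24, 2014.
\bibitem[Gab92]{Gab} D.~Gabai. Convergence groups are Fuchsian groups. \emph{Ann. of Math.}, 136, 1992.
\bibitem[GLW88]{GLW} \'E.~Ghys, R.~Langevin, and P.~Walczak. Entropie g\'eom\'etrique des feuilletages. \emph{Acta Math.}, 160, 1988.
\bibitem[Hin90]{Hin} A.~Hinkkanen. Abelian and nondiscrete convergence groups on the circle. \emph{Trans. Amer. Math. Soc.}, 318, 1990.
\bibitem[HV89]{HV} P.~de la Harpe and A.~Valette. La propri\'et\'e (T) de Kazhdan pour les groupes localement compacts. \emph{Ast\'erisque}, 175, 1989.
\bibitem[Kap14]{Kap} M.~Kapovich. Energy of harmonic functions and Gromov's proof of Stallings' theorem. \emph{Georgian Math. J.}, 21, 2014.
\bibitem[Kes59]{Kes} H.~Kesten. Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.}, 92, 1959; and Full Banach mean values on countable groups, \emph{Math. Scand.}, 7, 1959.
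\bibitem[KL05]{KL} D.~Kuske and M.~Lohrey. Logical aspects of Cayley-graphs: the group case. \emph{Ann. Pure Appl. Logic}, 131, 2005.
\bibitem[Lev98]{Lev} G.~Levitt. Non-nesting actions on real trees. \emph{Bull. London Math. Soc.}, 30, 1998.
\bibitem[Mar18]{Mar} A.~Margolis. Quasi-isometry invariance of group splittings over coarse Poincar\'e duality groups. \emph{Proc. London Math. Soc.}, 116, 2018.
\bibitem[Osi06]{Osi} D.~Osin. Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems. \emph{Mem. Amer. Math. Soc.}, 179, 2006.
\bibitem[Ota90]{Ota} J.-P.~Otal. Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative. \emph{Ann. of Math.}, 131, 1990.
\bibitem[Pap05]{Pap} P.~Papasoglu. Quasi-isometry invariance of group splittings. \emph{Ann. of Math.}, 161, 2005.
\bibitem[Pla75]{Pla} J.~Plante. Foliations with measure preserving holonomy. \emph{Ann. of Math.}, 102, 1975.
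\bibitem[RS86]{RS} N.~Robertson and P.~Seymour. Graph minors. II. Algorithmic aspects of tree-width. \emph{J. Algorithms}, 7, 1986.
\bibitem[Sta71]{Sta} J.~Stallings. \emph{Group theory and three-dimensional manifolds}. Yale University Press, 1971.
\bibitem[Tuk88]{Tuk} P.~Tukia. Homeomorphic conjugates of Fuchsian groups. \emph{J. Reine Angew. Math.}, 391, 1988.
\end{thebibliography}}

\end{document}
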